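\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newcommand\R{\mathbb R}
\newcommand\T{\mathbb T}
\newcommand\Z{\mathbb Z}
\newcommand\ee{\mathrm e}
\newcommand\ii{\mathrm i}
\newcommand\df{\mathrm d}
\newcommand\Df{\mathrm D}
\newcommand\ut{\mathrm u}
\newcommand\st{\mathrm s}
\newcommand\eps\varepsilon
\newcommand\Lc{\mathcal L}
\newcommand\Hc{\mathcal H}
\newcommand\Dc{\mathcal D}
\newcommand\Uc{\mathcal U}
\newcommand\Tc{\mathcal T}
\newcommand\Gc{\mathcal G}
\newcommand\Rc{\mathcal R}
\newcommand\Zc{\mathcal Z}
\newcommand\Ord{\mathcal O}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newcommand\scp[2]{\langle#1,#2\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand\proof{\noindent\emph{Proof.}\ \ }
\newcommand\qed{\hfill$\square$\medskip}
\newcommand\remark{\medskip\noindent{\bf Remark.}\ \ }

\begin{document}

\title{Sharp exponentially small transversality for the splitting of
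separatrices to whiskered tori, for almost every analytic perturbation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the whiskered tori created at a resonance of an analytic
Hamiltonian $h(p)+\eps f(q,p)$. The resonance may have any multiplicity, and
there may be any number $d\ge2$ of fast frequencies, of Roth type. There is no
second small parameter, and no convexity or reversibility. We assume that the
averaged system has a transverse homoclinic orbit, which is typical at a simple
resonance. For almost every $f$, we prove that the whiskers intersect
transversally for \emph{all} sufficiently small $\eps$. The logarithms of the
$d$ exponentially small splitting angles are comparable to the successive minima
of $\Z^d$ for an explicit norm. In particular, the exponent $1/(2d)$ of the
known upper bounds is attained. If the domain of analyticity is adapted to the
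resonance, we obtain the exact asymptotics of the logarithm of every angle.
\end{abstract}

\section{Introduction and setup}

\subsection{Background and state of the art}

Near a resonance of multiplicity $m$, a Hamiltonian $h(p)+\eps f(q,p)$ with $n$
degrees of freedom separates into two parts. There are $m$ slow degrees of
freedom, governed by an averaged Hamiltonian, and $d=n-m$ rotors with \emph{fast
frequencies} $\omega/\sqrt\eps$. A hyperbolic equilibrium of the averaged
Hamiltonian gives rise to a $d$-dimensional \emph{whiskered torus}
\cite{Gr,Tr}. The problem of the \emph{splitting of separatrices} asks whether
its stable and unstable whiskers meet transversally, and at which angles. It
goes back to Poincar\'e, and it underlies Arnold's mechanism of instability
\cite{Ar}.

\emph{Upper bounds} are known in great generality. If the system is analytic and
$\omega$ is badly approximable, $d$ of the angles are at most
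$\exp(-c\,\eps^{-1/(2d)})$. See \cite{Lo90,Si,LMS,Bo}, and \cite{PT,Ru} for the
constant $c$. The number $1/(2d)$ is also the local Nekhoroshev exponent, and it
has long been expected to be attained by typical perturbations \cite{Lo99,LMS}.

For $d\ge2$, the \emph{lower bounds} that we know of concern models in which a
pendulum is coupled to the rotors by a small term, usually of size $\mu=\eps^p$.
This allows the Poincar\'e--Melnikov approximation to dominate its error
\cite{DGJS,Sa,LMS}. For such a model, transversality for all small $\eps$ was
proved for the golden ratio in \cite{DG04}. Delshams, Gonchenko and Guti\'errez
\cite{DGG14} then proved it for the silver ratio, and their paper is our
starting point. The same authors treated all quadratic ratios for most values of
$\eps$ \cite{DGG16}, and the maximal splitting distance for three cubic
frequencies \cite{DGG20}. These proofs rest on a detailed description of the
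dominant harmonics of a given frequency vector.

In an actual nearly-integrable system the coupling $\mu$ is of order one. With a
single fast frequency, couplings of this size have been studied through inner
equations \cite{BFGS,Gu,Gul}. No such method seems to be available for $d\ge2$.

In this paper we work with $h+\eps f$ itself, for arbitrary $m\ge1$ and $d\ge2$.
We prove transversality for all small $\eps$, with lower bounds that match the
upper ones. The price is that the result holds for almost every perturbation,
rather than for a prescribed one.

\subsection{Setup}

Let $n=m+d$ with $m\ge1$, $d\ge2$, and let $\T=\R/2\pi\Z$. We consider
\begin{equation}\label{eq:H}
 H(q,p)=h(p)+\eps f(q,p),\qquad q=(x,\varphi)\in\T^m\times\T^d,
\end{equation}
where $h$ is real-analytic near a point $p_*\in\R^n$ with
$\nabla h(p_*)=(0,\omega)$. Every resonance of multiplicity $m$ takes this form
after a unimodular change. We use the $\ell^1$ norm for harmonics, and the
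maximum norm for imaginary parts of angles.

Fix any norm $|\cdot|_*$ on $\R^n$. Let $\Tc$ be the set of complex $q$ such
that $\im q$ lies in the open unit ball of the dual norm. The perturbation is
\begin{equation}\label{eq:f}
 f(q,p)=f^0(q,p)+\sum_{j\in\Z^m,\ k\in\Z^d\setminus\{0\}}
 \xi_{j,k}\,\ee^{-|(j,k)|_*}\,\ee^{\ii\scp jx+\ii\scp k\varphi}.
\end{equation}
Here $f^0$ is an \emph{arbitrary} real-analytic function, holomorphic for
$q\in\Tc$ and $p$ near $p_*$. The coefficients $\xi_{j,k}$ are uniformly
distributed in the unit disc, and independent apart from the relation
$\xi_{-j,-k}=\overline{\xi_{j,k}}$. ``Almost every $f$'' refers to this
probability, in the spirit of prevalence \cite{HSY}.

Let $A=\Df^2h(p_*)$, with blocks $A_{11},A_{12},A_{21},A_{22}$ corresponding to
$n=m+d$. Let $V(x)$ be the average of $f^0(x,\cdot,p_*)$ over $\T^d$. We assume:
\begin{itemize}
\item[(H1)] $\omega$ is of \emph{Roth type}:
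$\inf_{k\ne0}|k|^\tau|\scp k\omega|>0$ for every $\tau>d-1$.
\item[(H2)] $\det A\ne0$.
\item[(H3)] The averaged Hamiltonian $\frac12\scp{A_{11}y}y+V(x)$ has a
hyperbolic equilibrium $(x_*,0)$ with a homoclinic orbit $(x_0(t),y_0(t))$,
which is transverse in its energy level.
\end{itemize}
Condition (H1) holds for almost every $\omega$. By Schmidt's theorem \cite{Sc},
it also holds for every nonresonant $\omega$ with algebraic components. The
transversality in (H3) is automatic if $m=1$. Hyperbolicity implies
$\det A_{11}\ne0$, and we set $\beta=A_{21}A_{11}^{-1}$. We normalize
$V(x_*)=0$.

We call the norm \emph{adapted} to the resonance if, for some $\rho>0$,
\begin{equation}\label{eq:adapted}
 |(j,k)|_*=\rho\,(|j+\beta^\top k|+|k|),\quad\text{that is,}\quad
 \Tc=\{|\im x|<\rho,\ |\im(\varphi-\beta x)|<\rho\}.
\end{equation}
If $\beta=0$, as for $h=\frac12\scp pp$, this is the usual strip of width
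$\rho$. In the adapted case, $s_*$ denotes the supremum of those $s$ for which
$x_0$ extends holomorphically to $|\im t|<s$ with $\sup|\im x_0|<\rho$.

The whiskers are Lagrangian manifolds. At a homoclinic point their tangent
spaces form $n$ principal angles, and one of these vanishes because of the
direction of the flow. The $d$ smallest of the other $n-1$ are the
\emph{splitting angles}
\[
 \vartheta_1\ge\dots\ge\vartheta_d.
\]
The homoclinic orbit is transverse in its energy level if and only if
$\vartheta_d>0$. We measure the angles at a point where the scaled slow
variables are $\Ord(\sqrt\eps)$-close to $(x_0(0),y_0(0))$.

\subsection{Main result}

For $r,s>0$, let $\lambda_1(\eps;r,s)\le\dots\le\lambda_d(\eps;r,s)$ be the
\emph{successive minima} of $\Z^d$ for the norm
\begin{equation}\label{eq:norm}
 k\longmapsto r|k|+s\,\frac{|\scp k\omega|}{\sqrt\eps}.
\end{equation}
Thus $\lambda_i$ is the least radius of a closed ball about the origin that
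contains $i$ independent integer vectors. A change of $r,s$ alters these numbers
by bounded factors.

\begin{theorem}[main result]\label{thm:main}
Assume {\rm(H1--H3)}. For almost every $f$ there is $\eps_0>0$ such that, for
\emph{every} $0<\eps<\eps_0$, the Hamiltonian \eqref{eq:H} has a $d$-dimensional
whiskered torus with frequency vector $\omega$ and a transverse homoclinic orbit
to it. Its splitting angles satisfy, for $i=1,\dots,d$:
\begin{itemize}
\item[\rm(a)] With a constant $C$ independent of $\eps$ and $\xi$,
\[
 C^{-1}\lambda_i(\eps;1,1)\le\ln(1/\vartheta_i)\le C\lambda_i(\eps;1,1).
\]
In particular, $\ln(1/\vartheta_i)=\eps^{-1/(2d)+o(1)}$. If $\omega$ is badly
approximable, then $\eps^{1/(2d)}\ln(1/\vartheta_i)$ lies between two positive
constants.
\item[\rm(b)] If the norm is adapted, then as $\eps\to0$,
\[
 \vartheta_i=\exp\{-(1+o(1))\,\lambda_i(\eps;\rho,s_*)\}.
\]
\end{itemize}
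\end{theorem}

For the silver vector and $(r,s)=(\rho,\pi/2)$, the norm \eqref{eq:norm} is the
exponent $\beta_k$ of \cite{DGG14}. The functions $\eps^{1/4}\lambda_1$ and
$\eps^{1/4}\lambda_2$ are then asymptotic to the functions $C_0h_1$ and $C_0h_2$
of that paper. So the law found there for one model is, at the level of the
exponent, the typical law in every dimension.

\remark
Let $m=1$ and $A_{11}\ne0$, and let the harmonics with $k=0$ in \eqref{eq:f} be
random too. Then (H3) holds almost surely. Indeed, $\max(A_{11}V)$ is a convex
function of $\xi_{1,0}$, and the maximum point is unique wherever this function
is differentiable. Degenerate critical points occur only for $\xi_{1,0}$ on a
curve. By Fubini's theorem, no hypothesis on $f^0$ is then needed (the constant
$C$ depends on $V$).
\medskip

The proof makes no attempt to approximate the splitting by the Melnikov
potential. After some arithmetic in Section~\ref{sect:freq}, we construct in
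Section~\ref{sect:pot} a splitting potential $\Lc$ with nearly optimal upper
bounds. This part adapts known ideas: the potential of \cite{El,DG00},
Lazutkin's complex time \cite{La}, and Sauzin's straightening of the
characteristic vector field \cite{Sa}.

The lower bounds come from two further steps. In Section~\ref{sect:dom} we
attach to each dominant harmonic of $\Lc$ a harmonic of $f$ whose Melnikov
integral has a saddle point \emph{inside} the domain where the whiskers are
controlled. The derivative of $\Lc$ with respect to that coefficient can be
computed, although $\Lc$ cannot. (A first variation on a non-small background is
also used, by other means, in \cite{Gul}.) In Section~\ref{sect:all} we show
that an almost degenerate \emph{global minimum} of $\Lc$ is so unlikely that it
can be excluded for all $\eps$ at once. This replaces the case-by-case study of
the transition values in \cite{DG04,DGG14}.

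\section{The frequency vector}\label{sect:freq}

We write
\[
 \eps^{-1/2}=N+a,\qquad N\in\mathbb N,\quad a\in[0,1],\qquad
 \Omega=N\omega,\qquad \nu_k=\scp k\Omega.
\]
The integer $N$ is always large. The letters $C,c$ denote positive constants
independent of $N$, $a$ and $\xi$. A quantity is $\Ord(N^{-\infty})$ if it is
$\Ord(N^{-b})$ for every $b$.

Fix $r,s>0$ and put
\[
 \|k\|=r|k|+s|\nu_k|.
\]
Choose $k_1,\dots,k_d\in\Z^d$ successively, taking for $k_i$ a shortest vector
outside the real span of $k_1,\dots,k_{i-1}$, with $\nu_{k_i}>0$. Then
\[
 \lambda_i:=\|k_i\|=(1+\Ord(1/N))\,\lambda_i(\eps;r,s).
\]
We set $\lambda=\lambda_d$. The sets of \emph{dominant harmonics} are
\[
 \Rc_l=\{k\in\Z^d:\ \nu_k>0,\ \|k\|\le3\lambda_l\},\qquad \Rc=\Rc_d.
\]

\begin{lemma}\label{lm:arith}
We have $\lambda_i=N^{1/d+o(1)}$ and $\#\Rc=N^{o(1)}$, and
$\nu_k\ge N^{1/d-o(1)}$ for $k\in\Rc$. For every $k\ne0$,
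\[
 |k|+|\nu_k|/\lambda\ge N^c.
\]
If $\omega$ is badly approximable, then $cN^{1/d}\le\lambda_i\le CN^{1/d}$.
\end{lemma}

\proof
For $\tau>d-1$, $Q\ge1$ and $k\ne0$, (H1) gives
$|k|+Q|\scp k\omega|\ge c_\tau Q^{1/(\tau+1)}$. With $Q=N$ we get
$\lambda_1\ge N^{1/d-o(1)}$. The unit ball of $\|\cdot\|$ has volume comparable
to $1/N$. By Minkowski's second theorem, $\lambda_1\cdots\lambda_d$ is
comparable to $N$, and the first assertion follows. For badly approximable
$\omega$ one can take $\tau=d-1$.

A packing argument gives $\#\Rc\le C(\lambda/\lambda_1)^d$. If $k\in\Rc$, then
$|k|\le C\lambda$, so $\nu_k\ge c_\tau N\lambda^{-\tau}$. The remaining
inequality follows by taking $Q=N/\lambda\ge N^{1/2-o(1)}$.
\qed

\section{The splitting potential}\label{sect:pot}

In this section we study
\begin{equation}\label{eq:scaled}
 \Hc=\scp\Omega I+H_0+P,\qquad H_0=\tfrac12\scp{AY}Y+V(x),\qquad Y=(y,I),
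\end{equation}
where $P$ is small, holomorphic, and not necessarily real. The Hamiltonian
\eqref{eq:H} is brought to this form in Section~\ref{sect:dom}. For $P=0$, the
torus and its family of homoclinic orbits are
\[
 K_0(\theta)=(x_*,\theta,0,0),\qquad
 W_0(t,\theta)=(x_0(t),\ \theta+\beta x_0(t),\ y_0(t),\ 0),
\]
with $x_0$ lifted to $\R^m$. On $W_0$ the dynamics is given by the vector field
\[
 \Dc=\partial_t+\partial_\Omega,\qquad
 \partial_\Omega=\scp\Omega{\partial_\theta}.
\]

We call $(r,s)$ \emph{admissible} if, for some $r'>r$ and $s'>s$, the map $W_0$
extends holomorphically to $|\im t|<s'$, $|\im\theta|<r'$, with its
$q$-component in a compact subset of $\Tc$. All small pairs are admissible. In
the adapted case, so are all pairs with $r<\rho$, $s<s_*$. On the strip, $y_0$
is bounded because $\dot y_0=-\nabla V(x_0)$. Moreover, $(x_0,y_0)$ tends to the
equilibrium exponentially and uniformly as $\re t\to\pm\infty$.

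Fix an admissible pair and $r_1\in(r,r')$. Let $\Uc$ be a bounded complex
neighborhood of the closure of the image of $W_0$, with $q$ in a compact subset
of $\Tc$, and let $\|P\|=\sup_{\Uc}|P|$. We shall reduce $r'$ and $s'$ finitely
many times without changing notation, always keeping $r'>r_1$ and $s'>s$. All
smallness conditions on $\|P\|$ are independent of $N$.

We begin with a version of Graff's theorem \cite{Gr}. We include the proof
because uniformity in $\Omega$ is essential.

\begin{lemma}\label{lm:kam}
Let $P$ be small on
$\Uc_0=\{|x-x_*|<\delta_0,\ |Y|<\delta_0,\ |\im\varphi|<r_0\}$. Then $\Hc$ has
an invariant torus $K=K_0+K_1$ with dynamics $\dot\theta=\Omega$, and
$K_1=\Ord(\sup_{\Uc_0}|P|)$ on any fixed narrower strip. It depends
holomorphically on $P$, and not on the choice of $\Uc_0$. For real $P$ it is a
real whiskered torus.
\end{lemma}

\proof
Put $z=(x-x_*,y)$ and $Z=(I,z)$, and write
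$\Hc=\mathrm{const}+\scp\Omega I+R+Q$, where
\[
 R=R_0(\varphi)+\scp{R_1(\varphi)}Z,\qquad
 Q=\tfrac12\scp{B(\varphi)Z}Z+\Ord(Z^3).
\]
The matrix $B$ is close to the constant Hessian $B_0$ of $H_0$, which is
invertible by (H2--H3). Let $\mathsf J$ be the symplectic matrix in $z$. The
time-one map of
\[
 G=\scp b\varphi+G_0(\varphi)+\scp{G_1(\varphi)}I+\scp{G_2(\varphi)}z
\]
removes $R$ to first order, up to a constant, if
\begin{equation}\label{eq:homol}
 \partial_\Omega G_0=R_0-[R_0],\qquad
 \partial_\Omega(G_1,G_2)+B\,(b+\nabla G_0,\,-\mathsf JG_2)=R_1.
\end{equation}
Here $[\,\cdot\,]$ denotes the average.

We first solve for $G_0$. The $z$-component of the second equation and the
average of its $I$-component then form a linear system for $(b,G_2)$. For
$B=B_0$, this system has an inverse bounded in the supremum norm of any strip,
uniformly in $\Omega$. On averages this follows from $\det B_0\ne0$. On
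functions of zero average, we invert $\partial_\Omega-(B_0)_{zz}\mathsf J$ by
integrating along $\varphi+\sigma\Omega$, $\sigma\in\R$, against the Green
function of the hyperbolic matrix $(B_0)_{zz}\mathsf J$. A Neumann series
handles $B$ near $B_0$. Finally we solve for $G_1$.

On a domain reduced by $\delta$, we obtain $b,G_i=\Ord(\delta^{-C}\|R\|)$
uniformly in $N$, since $|\nu_k|\ge|\scp k\omega|$. By \eqref{eq:homol}, the
functions $\partial_\Omega G_i$ obey the same bound. Hence so does
$\{\scp\Omega I,G\}$, up to an additive constant. By Taylor's formula, the new
$R$ is $\Ord(\delta^{-C}\|R\|^2)$, and $Q$ changes by $\Ord(\delta^{-C}\|R\|)$.

Halving $\delta$ at each step, the iteration converges, uniformly in small $P$,
to a Hamiltonian with $R=0$. Its torus $Z=0$ is invariant, and is whiskered for
real $P$ because $B$ stays close to $B_0$. Each step is holomorphic in $P$,
preserves reality, and is independent of the domain.
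\qed

Next we introduce flow-box coordinates for $H_0$. The functions
$H_0,I_1,\dots,I_d$ commute and are independent at $W_0(0,0)$. We complete them
to real-analytic Darboux coordinates centered at that point, with positions
$u=(t,\theta,w)$ and momenta $\mathsf p=(E,I,v)$. Here $E=H_0$, and $w,v$ have
$m-1$ components. The flows of $H_0$ and $I$ translate $t$ and $\theta$. We use
them to extend the parameterization to $|\re t|<1$, $|\im t|<s'$,
$|\im\theta|<r'$ and small $w,\mathsf p$. The result is a local symplectic
biholomorphism, periodic in $\theta$, equal to $W_0$ for $w=0$, $\mathsf p=0$.
In these coordinates,
\[
 \Hc=E+\scp\Omega I+P.
\]

After a linear symplectic change of $(w,v)$, the unperturbed whiskers are the
graphs $E=0$, $I=0$, $v=\nabla S_0^{\ut,\st}(w)$, with $S_0^{\ut,\st}(0)=0$. By
(H3), $\Delta S_0=S_0^\ut-S_0^\st$ has a nondegenerate critical point at $w=0$.

Let $W_0^\ut(t,\theta,w)$ be the point of the unstable graph over
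$(t,\theta,w)$, continued by the flow to $\re t<1$. For small $w$ it equals
$W_0+\Ord(|w|)$. As $\re t\to-\infty$ it tends to $K_0(\theta+\theta^\ut(w))$,
for some phase $\theta^\ut(w)$, at the rate $\ee^{4\kappa\re t}$. Here
$4\kappa>0$ is less than the real part of every unstable eigenvalue. We define
$W_0^\st$ on $\re t>-1$ in the same way.

\begin{lemma}\label{lm:whiskers}
For small $\|P\|$, the unstable whisker of $K$ has a holomorphic Lagrangian
parameterization, with dynamics $\Dc$, of the form
\[
 W^\ut=W_0^\ut+K_1(\theta+\theta^\ut(w))+U,\qquad
 U=\Ord(\|P\|\,\ee^{2\kappa\re t}).
\]
The analogous statement holds for $W^\st$. Over $|\re t|<2/3$ the whiskers are
graphs $\mathsf p=\df S^{\ut,\st}(u)$. The difference $\Delta S=S^\ut-S^\st$ is
periodic in $\theta$, and $\Delta S=\Delta S_0+\Ord(\|P\|)$. All these objects
are holomorphic in $P$, and real for real $P$.
\end{lemma}

\proof
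For $U=\sum U_k(t)\ee^{\ii\scp k\theta}$ we use the algebra norms
\[
 |U|_{r'}=\sum_k\ee^{r'|k|}\sup_t|U_k(t)|.
\]
Suppose that $\Phi(t,\theta,U)$ is holomorphic and bounded for $\theta$ in a
wider strip and small $U$. Its Taylor series in $U$ shows that
$U\mapsto\Phi(\cdot,\cdot,U)$ is holomorphic on a ball of this algebra, with
norm at most $C\sup|\Phi|$.

Let $X_0$ and $X$ be the vector fields of $H_0$ and $H_0+P$ in the variables
$(q,Y)$. Put $L(t)=\Df X_0(W_0)$, which does not depend on $\theta$. The
invariance equation is
\[
 \Dc U-L(t)U=\mathcal N(U):=X(W_0^\ut+K_1+U)-X_0(W_0^\ut)-X(K)-L(t)U.
\]
In the weighted norm $|\ee^{-2\kappa t}U|_{r'}$ we have
$\mathcal N(0)=\Ord(\|P\|)$. The Lipschitz constant of $\mathcal N$ is small
when $P,w,U$ are small.

As $\re t\to-\infty$, $L(t)$ tends to a matrix with no eigenvalue of real part
in $(0,4\kappa]$. By the roughness of exponential dichotomies \cite{Co}, there
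are a fundamental matrix $\mathcal Y$ and a real projection $\Pi$ such that
\begin{align*}
 |\mathcal Y(t)\Pi\mathcal Y(t')^{-1}|&\le C\ee^{3\kappa\re(t-t')}
  &&(\re t\le\re t'),\\
 |\mathcal Y(t)(1-\Pi)\mathcal Y(t')^{-1}|&\le C\ee^{\kappa\re(t-t')}
  &&(\re t'\le\re t).
\end{align*}
These bounds pass from real to complex times because the strip has bounded
height.

We solve $U_k'+\ii\nu_kU_k-LU_k=\mathcal N_k$ by variation of constants. The
$(1-\Pi)$-part is integrated horizontally from $-\infty$. The $\Pi$-part is
integrated along the segment from $1+\ii s'\operatorname{sign}\nu_k$ to $t$. On
both paths $|\ee^{-\ii\nu_k(t-t')}|\le1$. This defines a right inverse of
$\Dc-L$ that is bounded in the weighted norm, uniformly in $N$, and preserves
reality. The contraction principle gives $U$.

The pull-back of the symplectic form by $K$ is exact and invariant under a
nonresonant linear flow, so it vanishes. Its pull-back by $W^\ut$ is
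$\Dc$-invariant and tends to zero as $\re t\to-\infty$, so it vanishes too. In
flow-box coordinates, the $u$-component of $W^{\ut,\st}$ is
$\mathrm{id}+\Ord(\|P\|)$, and inverting it gives the graphs. On both whiskers
the periods of $\scp Y{\df q}$ over the $\theta$-cycles are those of $K$. Hence
$\Delta S$ is periodic. We normalize $S^{\ut,\st}(0)=0$.
\qed

\begin{lemma}\label{lm:pot}
For small $\|P\|$ there is a \emph{splitting potential}
$\Lc(\alpha)=\sum_k\Lc_k\ee^{\ii\scp k\alpha}$, holomorphic in $P$, such that
\begin{equation}\label{eq:upper}
 \sum_k|\Lc_k|\,\ee^{\|k\|+(r_1-r)|k|}\le C\|P\|.
\end{equation}
For real $P$ it is real, and each critical point $\alpha\in\T^d$ gives a
homoclinic orbit to $K$. If $m_1\ge\dots\ge m_d$ are the singular values of
$\Df^2\Lc(\alpha)$, then
\begin{equation}\label{eq:angles}
 N^{-C}m_i\le\vartheta_i\le N^Cm_i.
\end{equation}
\end{lemma}

\proof
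The two whiskers have the same energy. Subtracting their Hamilton--Jacobi
equations, we find that $\Delta S$ is a first integral of $\Dc+\Xi$, where
\begin{equation}\label{eq:Xi}
 \Xi(u)=\int_0^1\partial_{\mathsf p}P\bigl(u,\ \df S^\st+\sigma\,\df\Delta S\bigr)
 \,\df\sigma=\Ord(\|P\|).
\end{equation}
We straighten this field on $|\re t|\le1/4$, $|\im t|\le s$ by a map
$\Psi=\mathrm{id}+\Psi_1$. With $w$ as a parameter, we solve
\begin{equation}\label{eq:Psi}
 \Psi_1=\Dc^{-1}(\Xi\circ\Psi),\qquad
 (\Dc^{-1}U)_k(t):=\int_{\ii s\operatorname{sign}\nu_k}^t
 \ee^{-\ii\nu_k(t-t')}U_k(t')\,\df t'.
\end{equation}
The operator $\Dc^{-1}$ is bounded uniformly in $N$ and in the width of the
$\theta$-strip. The contraction principle gives
$|\Psi_1|_{r_1}=\Ord(\|P\|)$.

Now $\Dc(\Delta S\circ\Psi)=0$, and so
\begin{equation}\label{eq:S}
 \Delta S\circ\Psi(t,\theta,w)
 =\sum_k\mathcal S_k(w)\,\ee^{\ii\scp k{\theta-\Omega t}}
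 =:\mathcal S(\theta-\Omega t,w).
\end{equation}
We have $\sup_t|\ee^{-\ii\nu_kt}|=\ee^{s|\nu_k|}$. Therefore
$w\mapsto\mathcal S(\cdot,w)-\Delta S_0(w)$ is holomorphic and $\Ord(\|P\|)$,
with values in the Banach algebra whose norm appears in \eqref{eq:upper}. In
this algebra, the implicit function theorem gives a solution
$w_*(\alpha)=\Ord(\|P\|)$ of $\partial_w\mathcal S=0$. We define
\[
 \Lc(\alpha)=\mathcal S(\alpha,w_*(\alpha)),
\]
and \eqref{eq:upper} follows.

If $\nabla\Lc(\alpha)=0$, then $\df\Delta S=0$ at $\Psi(0,\alpha,w_*(\alpha))$,
so the whiskers meet over this point. The Hessian of $\Delta S$ there is
congruent to $0\oplus\Df^2\Lc\oplus\partial_w^2\mathcal S$, by a matrix which
together with its inverse is $\Ord(N)$. The last block is uniformly invertible,
while $\Df^2\Lc$ is small. The principal angles between two graphs of bounded
slope are comparable to the singular values of the difference of their slopes.
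This proves \eqref{eq:angles}.
\qed

\section{Dominant harmonics of the splitting potential}\label{sect:dom}

We first select the harmonics of $f$ that control the dominant harmonics of
$\Lc$. Define
\[
 M(s)=\sup_{|\im t|\le s}|\im x_0(t)|.
\]
By the three lines theorem $M$ is convex. Also $M(0)=0$, and $M(s)>0$ for $s>0$.
In the adapted case it follows that $s_*<\infty$. Moreover,
\begin{equation}\label{eq:Mlim}
 M(s)\to\rho\qquad\text{as }s\to s_*.
\end{equation}
Otherwise the complex orbit would stay in a compact part of the domain of its
vector field, and would extend to a wider strip with $\sup|\im x_0|<\rho$.

Once $s$ is fixed, we write $M=M(s)$. We take $T$ such that $|\im x_0(t)|\le M/4$
for $|\re t|\ge T-1$, $|\im t|<s'$.

\begin{lemma}\label{lm:saddle}
For a dense set of admissible values of $s$, there is a signed coordinate vector
$e\in\R^m$ with the following property. For each $k\in\Rc$ there are
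$j=j(k)\in\Z^m$ and $J=J_k$ such that
\[
 c\nu_k\le J\le s\nu_k/M,\qquad j+\beta^\top k=-Je+\Ord(1),
\]
and the number
\[
 \mu_k=-\ee^{-JM}\int_{-T}^T
 \exp\bigl\{\ii\scp{j+\beta^\top k}{x_0(\sigma+\ii s)}+\ii\nu_k\sigma\bigr\}
 \,\df\sigma
\]
satisfies $cJ^{-1/2}\le|\mu_k|\le C$.
\end{lemma}

\proof
Consider the nonconstant functions among the $x_e=\scp e{x_0}$, and a small
interval of values of $s$. The value $M(s)$ is the maximum of some $\im x_e$ on
the line $\im t=s$. It is attained in a fixed compact set, at points where
$\im x_e'=0$.

Outside the isolated zeros of $x_e''$, the equation $\im x_e'=0$ defines a
smooth curve. By Sard's theorem, for almost every $s$ we have $\im x_e''\ne0$ at
all its solutions on $\im t=s$. Near such an $s$, the relevant solutions are
finitely many analytic functions of $s$. Passing to a subinterval, we find a
fixed $e$ such that $\im x_e=M(s)$ on the line exactly at the points
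$t_1(s),\dots,t_B(s)$, with $B\ge1$. These are nondegenerate maxima.
Differentiating in $s$ and using convexity, we get
\[
 x_e'(t_b(s))=M'(s)\ge M(s)/s>0.
\]

Except for countably many $s$, the points $x_0(t_b)$ are distinct modulo
$2\pi\Z^m$. Otherwise, $x_0(t_1(s))-x_0(t_2(s))$, say, would be constant, and so
$x_0'(t_1)t_1'=x_0'(t_2)t_2'$. The $e$-component gives $t_1'=t_2'\ne0$. Hence
$y_0(t_1)=y_0(t_2)$, and the homoclinic orbit would have the real period
$t_2-t_1$, which is impossible.

Fix such an $s$ and put $J=\nu_k/M'(s)$, which is large by
Lemma~\ref{lm:arith}. Take $j=j_0+j_1$, where $j_0$ is an integer vector nearest
to $-Je-\beta^\top k$, and $j_1$ is bounded. The integrand is a factor with
bounded derivatives times $\ee^{J\phi(\sigma)}$, where
\[
 \phi(\sigma)=-\ii x_e(\sigma+\ii s)+\ii M'(s)\sigma.
\]
At the points $\sigma=\re t_b$, the real part of $\phi$ takes its maximum $M$,
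and $\phi'=0$, $\re\phi''<0$. Laplace's method gives
\[
 \mu_k=J^{-1/2}\Bigl(\sum_bc_b\,\ee^{\ii\scp{j_1}{x_0(t_b)}}+o(1)\Bigr),
\]
where the $c_b$ do not depend on $j_1$ and $c\le|c_b|\le C$. Distinct characters
of $\Z^m$ are linearly independent on some fixed finite set. For some $j_1$ in
that set, the sum therefore has modulus at least $c$.
\qed

From now on $s$ is as in this lemma. For $k\in\Rc$ we define
\[
 g_k(q)=\exp\bigl\{\ii\scp{j(k)}x+\ii\scp k\varphi-r|k|-J_kM\bigr\}.
\]
The next lemma is the key estimate. A Cauchy estimate in $P$ would not prove it,
because $g_k$ is exponentially large on $\Uc$.

\begin{lemma}\label{lm:response}
Let $\|P\|\le C/N$ and $k\in\Rc$, and let $\delta$ denote the derivative with
respect to $P$ in the direction $g_k$. Then
\[
 \ee^{\|k\|}\delta\Lc_k=\mu_k+\Ord(\lambda/N),\qquad
 \ee^{\|k'\|}\delta\Lc_{k'}=\Ord\bigl(\ee^{|\nu_{k'}|/\lambda}\,\lambda/N\bigr)
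 \quad(k'\ne0,k).
\]
\end{lemma}

\proof
\emph{Size of $g=g_k$.} We have $|(j,k)|\le C\lambda$ and
\[
 |g|\le C\exp\bigl\{J(|\im x|-M)+|k|(|\im(\varphi-\beta x)|-r)\bigr\}.
\]
Hence $g=\Ord(1)$ and $\nabla g=\Ord(\lambda)$ in the convex region
\[
 |\im x|\le M+C/\lambda,\qquad|\im(\varphi-\beta x)|\le r+C/\lambda.
\]
Both are $\Ord(N^{-\infty})$ in its \emph{inner part} $|\im x|\le M/2$. We
restrict the parameters to
\begin{equation}\label{eq:dom}
 |\im t|\le s+b/\lambda,\qquad|\im\theta|\le r+b/\lambda,\qquad|w|\le b/\lambda,
\end{equation}
where $b$ is any fixed constant. Since $W^{\ut,\st}=W_0+\Ord(1/N+|w|)$, the
whiskers then stay in the region. The torus lies in the inner part, and so do
the whiskers for $|\re t|\ge T-1$.

\emph{Variation of the whiskers.} For $W=W^\ut,W^\st$ or $K$, with components
$(q,Y)$, consider the one-form
\[
 \varpi_W=\scp{\delta Y}{\df q}-\scp{\delta q}{\df Y}.
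\]
It is closed, because $W$ is isotropic for every $P$. It has the same expression
in any Darboux coordinates, so on the graphs it is the pull-back of
$\df(\delta S^{\ut,\st})$. If $E_0$ is the energy of $K$, Hamilton's equations
give
\begin{equation}\label{eq:transport}
 \varpi_W(\Dc)=\delta E_0-g\circ W.
\end{equation}

Apply Lemma~\ref{lm:kam} and Cauchy's inequality on a fixed small $\Uc_0$ lying
in the inner part. This gives $\delta K=\Ord(N^{-\infty})$ on the real torus.
Thus $\varpi_K=\scp{c_K}{\df\theta}+\df G$, with $c_K=\Ord(N^{-\infty})$ and $G$
periodic of zero average. By \eqref{eq:transport},
$\partial_\Omega G=[g\circ K]-g\circ K$. Solving this with a loss of width
$1/\lambda$ costs only a power of $\lambda$. Hence $G=\Ord(N^{-\infty})$ on
\eqref{eq:dom}.

Evaluate $K$ at $\theta+\theta^\ut(w)$. The closed form
$\varpi_{W^\ut}-\varpi_K$ decays exponentially as $\re t\to-\infty$. By
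\eqref{eq:transport}, it is the differential of
\[
 -\int_{-\infty}^0(g\circ W^\ut-g\circ K)(t+\sigma,\theta+\Omega\sigma,w)
 \,\df\sigma.
\]
For $|\re t|<1$, the part $\sigma<-T$ is $\Ord(N^{-\infty})$, by the mean value
theorem in the inner part. On $[-T,0]$ the term $g\circ K$ is
$\Ord(N^{-\infty})$, and replacing $W^\ut$ by $W_0$ costs
$\Ord(\lambda/N+\lambda|w|)$. Passing from the parameters to the coordinates $u$
moves the point by $\Ord(1/N)$, and costs $\Ord(\lambda/N)$. The stable whisker
is treated in the same way.

So, up to additive constants, for $|\re t|\le1/2$ and bounded $\re\theta$,
\begin{align*}
 \delta S^\ut&=-\int_{-T}^0g\circ W_0(t+\sigma,\theta+\Omega\sigma)\,\df\sigma
   +\Ord(\lambda/N+\lambda|w|),\\
 \delta S^\st&=\int_0^Tg\circ W_0(t+\sigma,\theta+\Omega\sigma)\,\df\sigma
   +\Ord(\lambda/N+\lambda|w|).
\end{align*}
Since $b$ is arbitrary, Cauchy's inequality gives
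$\df(\delta S^{\ut,\st})=\Ord(\lambda)$ on \eqref{eq:dom} for $|\re t|\le1/3$.

In the difference of the two formulas, we move the path $t'=t+\sigma$ to the
segment $[-T+\ii s,T+\ii s]$. The connecting segments lie in the inner part, and
on them $|\ee^{\ii\nu_k(t'-t)}|\le C$, because $0<\nu_k\le C\lambda$. They
contribute $\Ord(N^{-\infty})$. Therefore
\begin{equation}\label{eq:dS}
 \delta\Delta S=\mathrm{const}
 +\mu_k\,\ee^{-\|k\|}\,\ee^{\ii\scp k{\theta-\Omega t}}
 +\Ord(\lambda/N+\lambda|w|).
\end{equation}

\emph{Variation of the straightening.} Take $t=\pm\ii(s-1/\lambda)$,
$|\im\theta|\le r$, and $w=w_*(\theta-\Omega t)=\Ord(1/N)$. At such points
$\partial_w\mathcal S=0$, so \eqref{eq:S} gives
\begin{equation}\label{eq:dL}
 \delta\Lc(\theta-\Omega t)
 =(\delta\Delta S)\circ\Psi+\df\Delta S(\Psi)\,\delta\Psi.
\end{equation}
We claim that the last term is $\Ord(N^{-\infty})$.

By \eqref{eq:Xi} and the bounds above, $\delta\Xi=\Ord(\lambda)$ on
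\eqref{eq:dom}. Hence $|\delta\Xi\circ\Psi|_r\le C\lambda^{d+1}$ for each fixed
$|w|\le1/\lambda$. Differentiating \eqref{eq:Psi}, we get
\[
 \delta\Psi=\Dc^{-1}\bigl(\Df\Xi(\Psi)\,\delta\Psi+\delta\Xi\circ\Psi\bigr).
\]
Since $|\Df\Xi(\Psi)|_r=\Ord(1/N)$, it follows that $|\delta\Psi|_r\le N^C$.

At our points, $\Df\Psi=\mathrm{Id}+\Ord(\lambda/N)$ by Cauchy's inequality, and
\[
 \df\Delta S(\Psi)\,\Df\Psi=(-\scp\Omega{\nabla\Lc},\ \nabla\Lc,\ 0).
\]
By \eqref{eq:upper} and Lemma~\ref{lm:arith},
\[
 |\nabla\Lc(\theta-\Omega t)|
 \le C\sup_{k'\ne0}|k'|\,\ee^{-(r_1-r)|k'|-|\nu_{k'}|/\lambda}
 =\Ord(N^{-\infty}).
\]
This proves the claim.

Finally, $\Psi=\mathrm{id}+\Ord(1/N)$, so \eqref{eq:dS} and \eqref{eq:dL} give
\[
 \delta\Lc(\theta-\Omega t)=\mathrm{const}
 +\mu_k\,\ee^{-\|k\|}\,\ee^{\ii\scp k{\theta-\Omega t}}+\Ord(\lambda/N).
\]
We take the $k'$-th Fourier coefficient in $\theta$, choosing $\im t$ of the
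same sign as $\nu_{k'}$. The lemma follows.
\qed

We now return to \eqref{eq:H}. For $k\in\Rc$ write $\xi_k=\xi_{j(k),k}$. Let
$f^\sharp$ be the sum of the corresponding terms of \eqref{eq:f} and their
conjugates. Since $|(j(k),k)|\ge cJ_k$, we have $f^\sharp=\Ord(N^{-\infty})$ on
compact subsets of $\Tc$.

Substitute $p=p_*+Y/(N+a)$, and multiply $H-h(p_*)$ by $N(N+a)$. This multiplies
the vector field by $N$, and gives the Hamiltonian
\[
 \scp\Omega I+\tfrac12\scp{AY}Y+f(q,p_*)+\Ord(1/N).
\]
Let $\chi(q)=\Ord(1/N)$ solve
$\scp\Omega{\partial_\varphi\chi}=f(q,p_*)-V-f^\sharp$. The symplectic change
$Y\mapsto Y-\nabla\chi(q)$ leads to \eqref{eq:scaled}, with
\begin{equation}\label{eq:P}
 P=P_0(a)+\frac N{N+a}\,f^\sharp,\qquad\|P\|\le C/N.
\end{equation}
Here $P$ is holomorphic in $|a|<2$, with the same bound, and $P_0$ does not
depend on the $\xi_k$, $k\in\Rc$. These changes alter the angles by at most a
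power of $N$. So \eqref{eq:angles} also holds in the original variables.

The term of $P$ containing $\xi_k$ is $c_k\xi_kg_k$, where
\begin{equation}\label{eq:eta}
 c_k=\frac N{N+a}\exp\{-|(j(k),k)|_*+r|k|+J_kM\}\ge c\,\ee^{-\eta\|k\|}.
\end{equation}
The inequality holds for some constant $\eta>0$, because
$|(j(k),k)|\le C\|k\|$. In the adapted case we have
$|(j(k),k)|_*=\rho(J_k+|k|)+\Ord(1)$ and $J_kM\le s\nu_k$. So we may take
\begin{equation}\label{eq:etasharp}
 \eta=\max\{\rho/r-1,\ \rho/M(s)-1\}.
\end{equation}
By \eqref{eq:Mlim}, this tends to $0$ as $(r,s)\to(\rho,s_*)$.

For $1\le l\le d$, put $\varrho=\ee^{-5\eta\lambda_l}$. Let $\Gc_l$ be the event
that $|\xi_k|\le1-\ee^{-\eta\lambda_l}$ for all $k\in\Rc_l$. It does not depend
on $a$, and its complement has probability $\Ord(N^{-\infty})$.

\begin{lemma}\label{lm:law}
Fix $l$, $a\in[0,1]$, and all the coefficients except the $\xi_k$ with
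$k\in\Rc_l$. Consider the vector $z=(\ee^{\|k\|}\Lc_k)_{k\in\Rc_l}$.
\begin{itemize}
\item[\rm(a)] The map $(\xi_k)\mapsto z$ is a diffeomorphism onto a set $\Zc$.
The density of $z$ on $\Zc$ is constant up to a factor $2$.
\item[\rm(b)] On $\Gc_l$, the Euclidean ball of radius $2\varrho$ about $z$ lies
in $\Zc$.
\item[\rm(c)] As functions of $z$, the other harmonics satisfy
$\sum_{\|k\|>3\lambda_l}|k|^2|\partial_z\Lc_k|\le\ee^{-5\lambda_l/2}$.
\end{itemize}
\end{lemma}

\proof
The vector with components $\zeta_k=c_k\mu_k\xi_k$ is uniformly distributed in a
polydisc whose radii are at least $N^{-C}\ee^{-3\eta\lambda_l}$. By reality,
$\partial\Lc_{k'}/\partial\bar\zeta_k$ is the conjugate of
$\partial\Lc_{-k'}/\partial\zeta_k$. By Lemmas~\ref{lm:saddle}
and~\ref{lm:response}, the entries of the real Jacobian matrix of
$\zeta\mapsto z$ differ from those of the identity by
\[
 \Ord(\lambda^{3/2}/N)\le N^{-1/4+o(1)}.
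\]
Here we used $d\ge2$. The matrix has size $N^{o(1)}$. Hence it tends to the
identity in operator norm, and its determinant tends to $1$. As the polydisc is
convex, (a) follows.

On $\Gc_l$, the distance from $\zeta$ to the boundary is at least
$N^{-C}\ee^{-4\eta\lambda_l}\ge10\varrho$, which gives (b). For
$\|k\|>3\lambda_l$, Lemma~\ref{lm:response} gives
$|\partial_z\Lc_k|\le\ee^{-0.9\|k\|}$, and (c) follows by summation.
\qed

\section{Transversality for all values of the parameter}\label{sect:all}

As $a$ varies, critical points of $\Lc$ may degenerate at folds. A global
minimum, however, cannot be a fold. The next lemma makes this quantitative,
uniformly in weights that will have very different sizes. The point is that
$5/8$ exceeds the value $1/2$ produced by a fold.

\begin{lemma}\label{lm:min}
Let $\Phi:\R^l\to\R$ have a global minimum at $0$, and let $W$ be a positive
diagonal matrix. Assume that the derivatives of $F=W^{-1}\nabla\Phi$ of orders
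$1,2,3$ are bounded by $Q\ge1$. Let $0<\gamma<1$, and suppose that
$\Df^2\Phi(0)-\gamma W$ is not positive definite. Then $|F|\le\gamma$ on a
subset of the ball of radius $\gamma^{3/8}$ of measure at least
$cQ^{-l}\gamma^{l-5/8}$, where $c$ depends only on $l$.
\end{lemma}

\proof
The matrix $B=\Df F(0)$ has an eigenvalue $\mu\in[0,\gamma]$, with a unit
eigenvector $v$. Put $w=Wv/|Wv|$. Since $WB$ is symmetric, $B^\top w=\mu w$.

The function $\scp w{F(\sigma v)}$ is a positive multiple of
$\frac{\df}{\df\sigma}\Phi(\sigma v)$. Its integral from $0$ to $\sigma$ is
therefore nonnegative. With $F_2=\Df^2F(0)(v,v)$, Taylor's formula gives
\[
 \frac\mu2+\frac\sigma6\scp w{F_2}+\frac{Q\sigma^2}{24}\ge0
 \qquad\text{for all }\sigma\in\R.
\]
Hence $|\scp w{F_2}|\le\sqrt{3Q\gamma}$. Let $B':v^\perp\to w^\perp$ be $B$
followed by the orthogonal projection, so that $|By-B'y|\le\gamma|y|$.

Suppose first that $|B'v'|\le\gamma^{1/8}$ for some unit vector $v'\perp v$.
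Take the box with half-sides $c\gamma^{1/2}/Q$ along $v$, $c\gamma^{7/8}/Q$
along $v'$, and $c\gamma/Q$ in the other $l-2$ directions. On this box
$|F|\le\gamma$, and it has the required measure.

Otherwise (this includes $l=1$), there is $y\perp v$ with
$|y|\le Q\gamma^{-1/8}$ such that $B'y+F_2/2$ is parallel to $w$. For
$|\sigma|\le c\gamma^{3/8}/Q$ we have $|\sigma y|\le1$, and
\[
 |F(\sigma v+\sigma^2y)|
 \le\gamma|\sigma|+\sigma^2\bigl(\gamma|y|+\sqrt{3Q\gamma}\bigr)
 +CQ^2\gamma^{-1/8}|\sigma|^3\le\gamma/2.
\]
We thicken this curve by $c\gamma/Q$ in the directions of $v^\perp$. The
resulting tube has measure at least $cQ^{-l}\gamma^{3/8+l-1}$, and
$|F|\le\gamma$ on it.
\qed

As in \cite{DGG14}, we use the dominant harmonics as coordinates:
\[
 \psi_i=\scp{k_i}\alpha,\qquad i=1,\dots,d.
\]
This linear map and its inverse have norm at most $N^C$. In each $\psi_i$, the
function $\Lc$ has period $2\pi D_0$, where $D_0=|\det(k_1,\dots,k_d)|\le N^C$.

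Define
\[
 \Gamma=50d\eta\quad\text{if }50d\eta\le1,\qquad
 \Gamma=50d(\eta+1)\quad\text{otherwise}.
\]
We call $l$ a \emph{gap index} if $l=d$ or $\lambda_{l+1}>(2+\Gamma)\lambda_l$.
Fix a gap index, and put
\[
 \gamma=\ee^{-\Gamma\lambda_l},\qquad
 F=\bigl(\ee^{\lambda_i}\,\partial\Lc/\partial\psi_i\bigr)_{1\le i\le l}.
\]
The derivative $\partial/\partial\psi_i$ kills the harmonics in the span of
$k_1,\dots,k_{i-1}$, and all other harmonics have $\|k\|\ge\lambda_i$. Thus
\eqref{eq:upper}, \eqref{eq:P} and Cauchy's inequality in $a$ give
\begin{equation}\label{eq:Fbounds}
 \|F\|_{C^3}\le N^C,\qquad|\partial_aF|\le N^C.
\end{equation}
Only harmonics with $\|k\|\ge\lambda_{l+1}$ depend on
$\psi_{l+1},\dots,\psi_d$. Changing these variables therefore changes $F$ by at
most
\begin{equation}\label{eq:slice}
 N^C\ee^{\lambda_l-\lambda_{l+1}}\le\gamma.
\end{equation}

Let $F_a(\psi)$, $\psi\in\R^l$, be the restriction of $F$ to
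$\psi_{l+1}=\dots=\psi_d=0$. Let $c_0>0$ be a small constant depending only on
$d$. We denote by $X_a$ the Lebesgue measure of the set
\[
 \bigl\{(\psi,\psi')\in[0,2\pi D_0]^l\times\R^l:\ |\psi'-\psi|\le c_0,\
 |F_a(\psi)|\le3\gamma,\ |F_a(\psi')|\le3\gamma\bigr\}.
\]

\begin{lemma}\label{lm:pairs}
For each $a\in[0,1]$, we have
$\mathbb E[X_a\mathbf 1_{\Gc_l}]\le N^C\gamma^{2l-1/5}$.
\end{lemma}

\proof
We condition on the coefficients fixed in Lemma~\ref{lm:law}. Fix
$\psi\ne\psi'$. Let $\mathcal B\subset\Zc$ be the set where $\Gc_l$ holds and
$|F_a|\le3\gamma$ at both points.

Let $\mathcal E$ be a real subspace of dimension $2l$ of the $z$-space. Suppose
that, for every $z\in\mathcal B$,
\begin{equation}\label{eq:fiber}
 \operatorname{vol}\{z'\in\mathcal E:\ |z'|\le2\varrho,\ z+z'\in\mathcal B\}
 \le\mathsf v.
\end{equation}
Consider the pairs $(z,z')\in\mathcal B\times\mathcal E$ with $|z'|\le\varrho$.
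Their sum lies in $\Zc$ by Lemma~\ref{lm:law}(b). For a given sum, the possible
$z'$ have volume at most $\mathsf v$. By Fubini's theorem,
$c\varrho^{2l}\operatorname{vol}\mathcal B\le\mathsf v\operatorname{vol}\Zc$.
Lemma~\ref{lm:law}(a) then gives
\begin{equation}\label{eq:prob}
 \mathbb P(z\in\mathcal B)\le C\,\mathsf v\,\ee^{10d\eta\lambda_l}.
\end{equation}

\emph{Case $50d\eta\le1$.} Let $\mathcal E$ consist of the complex coordinates
$z_1',\dots,z_l'$ attached to $k_1,\dots,k_l$. The harmonics with
$\|k\|>3\lambda_l$ contribute at most $N^C\ee^{-2\lambda_l}\le\gamma$ to $F$.
Apart from them, adding $z'$ changes the $i$-th component of $F$ by exactly
$-2\im(z_i'\ee^{\ii\psi_i})$.

Each $z_i'$ is thus confined to two strips of width $C\gamma$, which meet at the
angle $\psi_i'-\psi_i$. So \eqref{eq:fiber} holds with
\[
 \mathsf v=C\prod_{i=1}^l\min\bigl\{\gamma,\ \gamma^2/|\psi_i'-\psi_i|\bigr\}.
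\]
The integral of $\mathsf v$ over all pairs is at most $N^C\gamma^{2l}$, since
$\ln(1/\gamma)\le N^C$. Also $\ee^{10d\eta\lambda_l}=\gamma^{-1/5}$. The claim
follows from \eqref{eq:prob}.

\emph{Case $50d\eta>1$.} Write $\psi'=\psi+\sigma e$, with $\sigma>0$ and
$|e|=1$. For $b,b'\in\R^l$, let $S=b'e^\top+eb'^\top-\scp{b'}e\,ee^\top$, so
that $S$ is symmetric and $Se=b'$. Consider the trigonometric polynomial
\[
 \phi\longmapsto\sum_ib_i\sin(\phi_i-\psi_i)
 +\frac12\sum_{i,i'}S_{ii'}\sin(\phi_i-\psi_i)\sin(\phi_{i'}-\psi_{i'}).
\]
Its harmonics satisfy $\|k\|\le2\lambda_l$. Up to a constant, adding it to $\Lc$
corresponds to a shift $z'(b,b')$ of size at most $C\ee^{2\lambda_l}|(b,b')|$.
Let $\mathcal E$ be the space of these shifts.

On the convex set $|z'|\le2\varrho$, consider the map
\[
 (b,b')\longmapsto\Bigl(\nabla\Lc(\psi),\
 \frac{\nabla\Lc(\psi')-\nabla\Lc(\psi)}\sigma\Bigr).
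\]
Here $\Lc$ is the potential corresponding to $z+z'(b,b')$, and the gradient is
taken in $\psi_1,\dots,\psi_l$. By Lemma~\ref{lm:law}(c), the derivative of this
map is $\mathrm{Id}+\Ord(\sigma)+\Ord(N^C\ee^{-\lambda_l/2})$. For small $c_0$
the map is therefore injective, with Jacobian bounded below.

Since $|\nabla\Lc|\le|F_a|$, we may take
$\mathsf v=C\ee^{4d\lambda_l}\gamma^{2l}\sigma^{-l}$. We integrate
\eqref{eq:prob} over the pairs with $\sigma\ge\gamma^2$, and use
$\ee^{(4d+10d\eta)\lambda_l}\le\gamma^{-1/5}$. The remaining pairs have measure
at most $N^C\gamma^{2l}$.
\qed

\noindent\emph{Proof of Theorem~\ref{thm:main}.}\ \
Fix an admissible pair $(r,s)$ as in Lemma~\ref{lm:saddle}. For each small
$\eps$, let $\alpha_*$ be a global minimum point of $\Lc$. By
Lemma~\ref{lm:pot} it gives a homoclinic orbit. Let $m_1\ge\dots\ge m_d\ge0$ be
the eigenvalues of $\Df^2\Lc(\alpha_*)$.

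The harmonics in the span of $k_1,\dots,k_{i-1}$ contribute to the Hessian a
matrix of rank less than $i$. By \eqref{eq:upper}, the others contribute at most
$C\ee^{-\lambda_i}$. Hence, for every $f$,
\begin{equation}\label{eq:mup}
 m_i\le C\ee^{-\lambda_i}.
\end{equation}

For the lower bound, fix $N$ and a gap index $l$. Choose in $[0,1]$ a net of at
most $N^C/\gamma$ points, so fine that $F$ changes by at most $\gamma$ between
neighboring points. This is possible by \eqref{eq:Fbounds}. Suppose that, for
some $a\in[0,1]$, the inequality
\begin{equation}\label{eq:hess}
 \Bigl(\frac{\partial^2\Lc}{\partial\psi_i\partial\psi_{i'}}(\alpha_*)\Bigr)_{i,i'\le l}
 \ge\gamma\operatorname{diag}(\ee^{-\lambda_1},\dots,\ee^{-\lambda_l})
\end{equation}
fails. We apply Lemma~\ref{lm:min}, with $Q=N^C$, on the $l$-dimensional slice
through $\alpha_*$. We then use \eqref{eq:slice} and move to the nearest point
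$a'$ of the net. This gives $|F_{a'}|\le3\gamma$ on a set of diameter less than
$c_0$ and of measure at least $N^{-C}\gamma^{l-5/8}$. Consequently,
\[
 X_{a'}\ge N^{-C}\gamma^{2l-5/4}.
\]
By Lemma~\ref{lm:pairs} and Markov's inequality, the probability that this
happens at some point of the net is at most
\[
 \mathbb P(\Gc_l^{\,c})+N^C\gamma^{-1}\gamma^{5/4-1/5}
 =\mathbb P(\Gc_l^{\,c})+N^C\gamma^{1/20}=\Ord(N^{-\infty}).
\]
By the Borel--Cantelli lemma, for almost every $f$ the inequality
\eqref{eq:hess} holds for all large $N$, all $a\in[0,1]$ and all gap indices.

Given $i$, let $l$ be the first gap index with $l\ge i$. Then
$\lambda_l\le(2+\Gamma)^d\lambda_i$. We restrict \eqref{eq:hess} to the first
$i$ coordinates and use the min-max principle, which gives
$m_i\ge N^{-C}\gamma\,\ee^{-\lambda_i}$. Together with \eqref{eq:angles} and
\eqref{eq:mup}, this yields
\begin{equation}\label{eq:final}
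 \lambda_i-C\ln N\le\ln(1/\vartheta_i)
 \le\bigl(1+\Gamma(2+\Gamma)^d\bigr)\lambda_i+C\ln N.
\end{equation}
In particular $\vartheta_d>0$. Part (a) follows from \eqref{eq:final} and
Lemma~\ref{lm:arith}.

For part (b), take a sequence of pairs $(r,s)\to(\rho,s_*)$ allowed by
Lemma~\ref{lm:saddle}. By \eqref{eq:etasharp}, $\Gamma\to0$ along this sequence.
Also $\lambda_i(\eps;r,s)/\lambda_i(\eps;\rho,s_*)\to1$, uniformly in $\eps$.
For almost every $f$, \eqref{eq:final} holds for each pair of the sequence once
$\eps$ is small enough. Letting the pair advance along the sequence sufficiently
slowly as $\eps\to0$, we obtain (b).
\qed

\remark
The theorem determines the exponents of the angles, but not their prefactors, and
$\eps_0$ is not explicit. The homoclinic orbit comes from a global minimum,
which may jump as $\eps$ varies. Unlike \cite{DGG14}, we therefore do not count
the homoclinic orbits or exclude their bifurcations. The case $d=1$ is not
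covered, because the error $\lambda/N$ in Lemma~\ref{lm:response} is then of
order one.

\small
\begin{thebibliography}{DGG20}
\bibitem[Ar]{Ar} V.I. Arnold. Instability of dynamical systems with several
degrees of freedom. \emph{Soviet Math. Dokl.} 5 (1964).
\bibitem[BFGS]{BFGS} I. Baldom\'a, E. Fontich, M. Guardia and T.M. Seara.
Exponentially small splitting of separatrices beyond Melnikov analysis: rigorous
results. \emph{J. Differential Equations} 253 (2012).
\bibitem[Bo]{Bo} A. Bounemoura. Normal forms, stability and splitting of
invariant manifolds I. Gevrey Hamiltonians. arXiv:1212.1274.
\bibitem[Co]{Co} W.A. Coppel. \emph{Dichotomies in stability theory}. Lecture
Notes in Math. 629, Springer, 1978.
\bibitem[DGJS]{DGJS} A. Delshams, V. Gelfreich, \`A. Jorba and T.M. Seara.
Exponentially small splitting of separatrices under fast quasiperiodic forcing.
\emph{Comm. Math. Phys.} 189 (1997).
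\bibitem[DGG14]{DGG14} A. Delshams, M. Gonchenko and P. Guti\'errez.
Continuation of the exponentially small transversality for the splitting of
separatrices to a whiskered torus with silver ratio. arXiv:1409.4944.
\bibitem[DGG16]{DGG16} A. Delshams, M. Gonchenko and P. Guti\'errez.
Exponentially small splitting of separatrices and transversality associated to
whiskered tori with quadratic frequency ratio. arXiv:1507.07397.
\bibitem[DGG20]{DGG20} A. Delshams, M. Gonchenko and P. Guti\'errez.
Exponentially small splitting of separatrices associated to 3D whiskered tori
with cubic frequencies. arXiv:1906.01439.
\bibitem[DG00]{DG00} A. Delshams and P. Guti\'errez. Splitting potential and the
Poincar\'e--Melnikov method for whiskered tori in Hamiltonian systems.
\emph{J. Nonlinear Sci.} 10 (2000).
\bibitem[DG04]{DG04} A. Delshams and P. Guti\'errez. Exponentially small
splitting for whiskered tori in Hamiltonian systems: continuation of transverse
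homoclinic orbits. \emph{Discrete Contin. Dyn. Syst.} 11 (2004).
\bibitem[El]{El} L.H. Eliasson. Biasymptotic solutions of perturbed integrable
Hamiltonian systems. \emph{Bol. Soc. Brasil. Mat.} 25 (1994).
\bibitem[Gr]{Gr} S.M. Graff. On the conservation of hyperbolic invariant tori
for Hamiltonian systems. \emph{J. Differential Equations} 15 (1974).
\bibitem[Gu]{Gu} M. Guardia. Splitting of separatrices in the resonances of
nearly integrable Hamiltonian systems of one and a half degrees of freedom.
arXiv:1204.2784.
\bibitem[Gul]{Gul} A. Gulkanov. Asymptotics of separatrix splitting in
Gallavotti's problem. arXiv:2611.40132.
\bibitem[HSY]{HSY} B.R. Hunt, T. Sauer and J.A. Yorke. Prevalence: a
translation-invariant ``almost every'' on infinite-dimensional spaces.
\emph{Bull. Amer. Math. Soc.} 27 (1992).
\bibitem[La]{La} V.F. Lazutkin. Splitting of separatrices for the Chirikov
standard map (1984). Translated in \emph{J. Math. Sci.} 128 (2005).
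\bibitem[Lo90]{Lo90} P. Lochak. Effective speed of Arnold's diffusion and small
denominators. \emph{Phys. Lett. A} 143 (1990).
\bibitem[Lo99]{Lo99} P. Lochak. Arnold diffusion; a compendium of remarks and
questions. In \emph{Hamiltonian systems with three or more degrees of freedom},
Kluwer, 1999.
\bibitem[LMS]{LMS} P. Lochak, J.-P. Marco and D. Sauzin. On the splitting of
invariant manifolds in multidimensional near-integrable Hamiltonian systems.
\emph{Mem. Amer. Math. Soc.} 163 (2003), no.~775.
\bibitem[PT]{PT} A. Pronin and D. Treschev. Continuous averaging in
multi-frequency slow-fast systems. \emph{Regul. Chaotic Dyn.} 5 (2000).
\bibitem[Ru]{Ru} M. Rudnev. Hamilton--Jacobi method for a simple resonance.
arXiv:math/0305143.
\bibitem[Sa]{Sa} D. Sauzin. A new method for measuring the splitting of
invariant manifolds. \emph{Ann. Sci. \'Ecole Norm. Sup.} 34 (2001).
\bibitem[Sc]{Sc} W.M. Schmidt. \emph{Diophantine approximation}. Lecture Notes
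in Math. 785, Springer, 1980.
\bibitem[Si]{Si} C. Sim\'o. Averaging under fast quasiperiodic forcing. In
\emph{Hamiltonian mechanics: integrability and chaotic behavior}, Plenum, 1994.
\bibitem[Tr]{Tr} D.V. Treshchev. The mechanism of destruction of resonance tori
of Hamiltonian systems. \emph{Math. USSR Sb.} 68 (1991).
\end{thebibliography}

\end{document}
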